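\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\R}{\mathbb R}
\renewcommand{\S}{\mathbb S}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Hess}{\mathrm{Hess}\,}
\newcommand{\D}{\mathsf D}
\newcommand{\K}{\mathsf K}
\newcommand{\Q}{\mathsf Q}
\newcommand{\I}{\mathsf I}

\title{The area of uniformly convex boundaries\\ under nonnegative Ricci curvature in dimension seven}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
X.~Wang conjectured that if a compact Riemannian manifold has nonnegative Ricci curvature, and if the principal curvatures of its boundary are at least $1$, then the area of the boundary is at most that of the unit sphere. We prove this conjecture in dimension seven, together with the sharp bound on the volume, and show that equality singles out the Euclidean unit ball: this is a \emph{rigidity result}. Integration over pairs of boundary points reduces the problem to an inequality in three real variables, which we call a \emph{calibration}. It is built from a Gegenbauer function. The construction does not extend to dimension eight.

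\smallskip\noindent{\bf Keywords.} Ricci curvature; convex boundary; volume comparison; chords; calibration; rigidity

\smallskip\noindent MSC (2020): 53C20; 53C21; 53C24; 53C65
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction and main results}\label{Sec:Intro}

Consider a compact, connected, smooth Riemannian manifold $M$ of dimension $n=m+1\ge3$, with nonempty boundary $\Sigma$. Write $\nu$ for the outward unit normal, $\Pi(X,Y)=\langle\nabla_X\nu,Y\rangle$ for the second fundamental form of $\Sigma$ and $H$ for its trace. Throughout this note we assume that
\begin{equation}\label{Hyp}
\Ric\ge0\quad\mbox{in }M\,,\qquad\Pi\ge1\quad\mbox{on }\Sigma\,.
\end{equation}
The model is the unit ball $\mathbb B^n$ of $\R^n$. X.~Wang conjectured in~\cite[Conjecture~2]{Wang} that it has the largest boundary:
\[
\tag{W}
|\Sigma|\le|\S^{n-1}|\,.
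\]
This would be a version of Bishop's theorem in which the positivity comes from the boundary. The difficulty is that~\eqref{Hyp} gives no pointwise lower bound on the Ricci curvature of $\Sigma$.

We shall estimate $|\Sigma|^2$ by means of \emph{chords}, that is, minimizing geodesics of $M$ between two distinct points of $\Sigma$. To a chord we attach its half length $t$ and the cosines $z_1$, $z_2$ of the angles that it makes with the normal at its two ends. In the unit ball, $t=z_1=z_2$. Given a function $f$ of one variable, let us define
\[
\D(t,z):=t^m+\frac{1-z^2}{2\,z}\,f'(t)+\frac{m\,z}{2\,t}\,f(t)-\Big(m-1+\frac1{z^2}\Big)\,f(t)\,.
\]
A \emph{calibration} consists of a function $f\in C^1([0,\infty))$, positive on $(0,\infty)$, with $f(0)=0$ and $f'(t)=O(t^2)$ as $t\to0$, and of a bounded continuous function $\K:(0,1]\to(0,\infty)$, such that
\[
\tag{C}
\D(t,z_1)+\D(t,z_2)\le\K(z_1)\,z_2+\K(z_2)\,z_1\quad\forall\,t>0\,,\;z_1,z_2\in(0,1]\,,
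\]
with equality when $t=z_1=z_2$.

\begin{lem}\label{lem:crit}
If there is a calibration in dimension $n$, then {\rm (W)} holds for every $n$-dimensional manifold which satisfies~\eqref{Hyp}.
\end{lem}

We show that a calibration exists for $n=7$, and obtain our main result.

\begin{thm}\label{Thm:Main}
Let $n=7$ and assume~\eqref{Hyp}. Then
\[
|\Sigma|\le|\S^6|\quad\mbox{and}\quad|M|\le|\mathbb B^7|\,.
\]
Equality holds in either inequality if and only if $M$ is isometric to the closed unit ball of $\R^7$.
\end{thm}

By~\cite[Theorem~1.2]{YZ}, a complete manifold with nonempty boundary which satisfies~\eqref{Hyp} is compact, so that completeness would be enough in Theorem~\ref{Thm:Main}. The proof has two parts.
\begin{itemize}
\item[(i)] The distance to a boundary point obeys two integral inequalities on $\Sigma$, which come from the Laplacian comparison and from Bishop's theorem. The second one involves the angles at both ends of a chord. Symmetrizing in the two ends gives Lemma~\ref{lem:crit}: see Section~\ref{Sec:Chords}.
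\item[(ii)] The equality case of (C) dictates a differential equation for $f$, and determines $\K$. For $n=7$ the solution is not a polynomial, $\K$ is not monotone and $t\mapsto\D(t,z)$ can have a second local maximum. Inequality (C) is true nevertheless, by a narrow margin. It is proved in Section~\ref{Sec:1d}.
\end{itemize}
The cases of equality are dealt with in Section~\ref{Sec:Rigidity}. Let us stress that we do not prove (W) in all dimensions: we explain at the end of the note why the construction fails for $n=8$.

\medskip
Under nonnegative sectional curvature, (W) follows from the Gauss equation and Bishop's theorem. Under~\eqref{Hyp}, it is proved for $n=3$ in~\cite[Theorem~7]{Wang}, by combining the bound $\lambda_1(\Sigma)\ge n-1$ of~\cite{Xia} with Hersch's inequality on the two-sphere. We know of no published proof in any dimension $n\ge4$; see~\cite{XZ,YZ} for recent accounts. Wang proposed to derive (W) from a Liouville theorem for a nonlinear Neumann problem. That statement would imply Escobar's conjecture on the first Steklov eigenvalue, which is false by~\cite{SWW}; see also~\cite{JS}.

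Our method has precedents in the isoperimetric problem under an \emph{upper} bound on the curvature. Integration over chords was used there by C.B.~Croke in~\cite{Croke}. The idea of looking for a dual inequality between the length of a chord and its two angles is due to B.~Kloeckner and G.~Kuperberg~\cite{KK}, and integrals over pairs of boundary points are the basis of~\cite{CGW}. Under~\eqref{Hyp} and for $n=3$, C.~Xia and J.~Zheng combine in~\cite{XZ} a Jacobian comparison with a divergence inequality on $\Sigma$ for a semiconcave distance function, in order to compare isoperimetric profiles. Lemma~\ref{lem:div} below is an inequality of the same kind.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Boundary chords: proof of Lemma~\ref{lem:crit}}\label{Sec:Chords}

We regard $M$ as a domain in a slightly larger manifold. Since $\Sigma$ is strictly convex, any two points of $M$ are joined by a minimizing geodesic, and a nonconstant geodesic segment of $M$ can meet $\Sigma$ only at its ends, where it is transversal.

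Fix $y\in\Sigma$ and let $r$ be the restriction to $\Sigma$ of the distance to $y$ in $M$. For a chord $\gamma:[0,\ell]\to M$ from $y$ to $x$, parametrized by arc length, we set
\[
z:=\langle\gamma'(\ell),\nu(x)\rangle\,,\qquad z':=-\,\langle\gamma'(0),\nu(y)\rangle\,.
\]
By compactness, $z$ is bounded below by a positive constant when $x$ stays away from $y$. For short chords we have $z\ge\ell/4$. Indeed, such a chord is almost tangent to the level sets of the distance $\delta$ to $\Sigma$, so that $(\delta\circ\gamma)''\le-1/2$, while $\delta\circ\gamma$ vanishes at $0$ and $\ell$.

\begin{lem}\label{lem:div}
For almost every $x\in\Sigma$ there is only one chord from $y$ to $x$. If $f\in C^1([0,\infty))$ is positive on $(0,\infty)$, with $f(0)=0$ and $f'(t)=O(t^2)$, then, with $t=r/2$,
\[
|\Sigma|\le\int_\Sigma t^{-m}\,\D(t,z)\,dx\,.
\]
Equality holds for the unit ball, and in general it implies that $\Pi=1$.
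\end{lem}

\begin{proof}
Let $\gamma$ be a chord from $y$ to $x$. For $\xi\in T_xM$ small, let $\xi(s)$ be its parallel transport along $\gamma$, and let $\varrho(\exp_x\xi)$ be the length of the curve $s\mapsto\exp_{\gamma(s)}\big(s\,\xi(s)/\ell\big)$. The function $\varrho$ is smooth near $x$. By the first and second variation formulas and $\Ric\ge0$, it satisfies at $x$
\[
\varrho=\ell\,,\quad\nabla\varrho=\gamma'(\ell)\,,\quad\Hess\varrho\,(\gamma'(\ell),\cdot)=0\,,\quad\Delta\varrho\le m/\ell\,.
\]
If $\exp_x\xi\in\Sigma$, the curve stays in $M$, because it is $C^1$ close to $\gamma$, which is transversal at both ends. Hence $\varrho|_\Sigma$ touches $r$ from above at $x$. These barriers are uniform on compact subsets of $\Sigma\setminus\{y\}$, so that $r$ is locally semiconcave there. At a point where $r$ is differentiable we get $\gamma'(\ell)=\nabla r+z\,\nu$ with $z=\sqrt{1-|\nabla r|^2}$, and the chord is unique.

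Consider on $\Sigma$ the elliptic operator
\[
\mathcal Lu:=\mathrm{div}_\Sigma\,\frac{\nabla u}{\sqrt{1-|\nabla u|^2}}\,.
\]
By Alexandrov's theorem, $r$ is twice differentiable at almost every $x$, and $\mathcal Lr\le\mathcal L\varrho$ at such a point. The Hessian of $\varrho|_\Sigma$ at $x$ is $\Hess\varrho-z\,\Pi$. Moreover $\Hess\varrho\,(\nabla r,\nabla r)=z^2\,\Hess\varrho\,(\nu,\nu)$, since $\nabla r+z\,\nu$ is in the kernel of $\Hess\varrho$. The two terms in $\Hess\varrho\,(\nu,\nu)$ therefore cancel in $\mathcal L\varrho$, and
\begin{equation}\label{Lr}
\mathcal Lr\le\frac{\Delta\varrho}z-H-\frac{\Pi(\nabla r,\nabla r)}{z^2}\le\frac m{r\,z}-\Big(m-1+\frac1{z^2}\Big)\quad\mbox{a.e.}
\end{equation}
This also holds in the sense of distributions on $\Sigma\setminus\{y\}$. To see it, mollify $r$ in a small chart. The mollified functions $r_\varepsilon$ have Hessians which are uniformly bounded above and gradients of norm uniformly smaller than $1$. Their first and second derivatives converge almost everywhere to those of $r$. Thus $\mathcal Lr_\varepsilon$ is uniformly bounded above, and Fatou's lemma applies.

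Let $\varphi(r):=t^{-m}f(t)$, so that $\varphi=O(r^{3-m})$ and $\varphi'=O(r^{2-m})$. We test~\eqref{Lr} with $\varphi(r)\,\chi(r/\varepsilon)$, where $\chi\ge0$ is smooth, vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. Since $z\ge r/4$ near $y$, the term containing $\chi'$ contributes $O(\varepsilon)$, and the other integrands are $O(r^{1-m})$. As $\varepsilon\to0$ we obtain
\[
\int_\Sigma\Big(\frac{m\,\varphi}{r\,z}+\frac{1-z^2}z\,\varphi'-\Big(m-1+\frac1{z^2}\Big)\,\varphi\Big)\,dx\ge0\,,
\]
and the integrand is $t^{-m}\,\D(t,z)-1$. In the unit ball,~\eqref{Lr} is an identity. In general, equality requires $H=m$ almost everywhere, that is, $\Pi=1$.
\end{proof}

Let $\S^m_+$ be the open hemisphere of inward unit vectors $\xi$ at $y$, on which $z'=-\langle\xi,\nu(y)\rangle$. Let $U\subset\S^m_+$ be the set of the initial directions of the chords issued from $y$.

\begin{lem}\label{lem:bishop}
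If $\K:(0,1]\to(0,\infty)$ is bounded and continuous, then
\[
\int_\Sigma\K(z')\,z\,r^{-m}\,dx\le\int_{\S^m_+}\K(z')\,d\xi\,.
\]
Equality holds if and only if almost every $\xi\in\S^m_+$ belongs to $U$ and $R(\cdot,\gamma')\,\gamma'=0$ along the corresponding chord, where $R$ is the curvature tensor.
\end{lem}

\begin{proof}
By transversality, the exit time $\ell(\xi)$ and the exit point $x(\xi)$ are smooth near each $\xi\in U$. The Jacobian of $\xi\mapsto x(\xi)$ is $J/z$, where $J$ is the Jacobian of $\xi\mapsto\exp_y(\ell\,\xi)$ at fixed $\ell=\ell(\xi)$. Almost every $x$ has exactly one preimage in $U$. By the area formula, the left-hand side is $\int_U\K(z')\,J\,\ell^{-m}\,d\xi$. A chord has no point conjugate to $y$ before its end, so that $J\le\ell^m$ by Bishop's theorem, with equality if and only if $R(\cdot,\gamma')\,\gamma'=0$ along the chord.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:crit}]
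For almost every $(x,y)\in\Sigma^2$ the chord is unique. Exchanging $x$ and $y$ preserves $t$ and exchanges $z$ and $z'$. We integrate Lemmas~\ref{lem:div} and~\ref{lem:bishop} in $y$ and use (C) in between:
\begin{multline}\label{chain}
2\,|\Sigma|^2\le\iint_{\Sigma^2}t^{-m}\,\big(\D(t,z)+\D(t,z')\big)\,dx\,dy\\
\le2\iint_{\Sigma^2}t^{-m}\,\K(z')\,z\,dx\,dy\le2^{m+1}\,|\Sigma|\int_{\S^m_+}\K(z')\,d\xi\,.
\end{multline}
For the unit ball $t=z=z'$, and all three inequalities are equalities. Hence $2^m\int_{\S^m_+}\K(z')\,d\xi=|\S^m|$, and (W) follows.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{One-dimensional estimates: a calibration in dimension seven}\label{Sec:1d}

In this section $m=6$. We write $v=1/z\ge1$ and $w=1-t$. Decimal numbers are exact unless they follow the sign $\approx$. We first work with $t\in[0,1]$; the range $t>1$ is treated last.

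If (C) holds, then $t\mapsto\D(t,z)$ is maximal at $t=z$. The condition $\partial_t\D=0$ on the diagonal reads
\begin{equation}\label{ODEf}
(1-t^2)\,f''-\Big(\frac2t+4\,t\Big)\,f'-6\,f+12\,t^6=0\,.
\end{equation}
To solve it, let us define $S(w):=\sum_{k\ge0}\sigma_k\,w^k$ by
\[
\sigma_0=1\,,\qquad\frac{\sigma_{k+1}}{\sigma_k}=\frac{k^2+7\,k+16}{2\,(k+1)\,(k+4)}\,.
\]
This ratio decreases to $1/2$, so that the radius of convergence is $2$. The functions $u_j(t):=S^{(j)}(1-t)$ are positive on $[0,1]$, and they satisfy $u_j'=-\,u_{j+1}$ and
\begin{equation}\label{rec}
(1-t^2)\,u_{j+2}+(8+2\,j)\,t\,u_{j+1}=(j^2+7\,j+16)\,u_j\,.
\end{equation}
We set
\[
B:=\frac9{S(1)}\,,\quad G:=\frac{9+72\,t^2+204\,t^4-B\,u_0}{170}\,,\quad N:=\frac12\,\Big(G'-\frac Gt\Big)\,,\quad f(t):=\int_0^ts\,G(s)\,ds\,.
\]
Then $G(0)=0$, and $(1-t^2)\,G''-8\,t\,G'-16\,G+72\,t^4=0$ by~\eqref{rec}. As a consequence,
\begin{equation}\label{fG}
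3\,f=t\,(1-t^2)\,N-3\,t^2\,G+6\,t^6\,,
\end{equation}
since both sides vanish at $0$ and have the same derivative. This identity is~\eqref{ODEf}. With $a:=G'(0)=B\,S'(1)/170$, we also have $G''(0)=0$ and $G'''(0)=24\,a$.

We need rough values of $B$ and $a$. One finds
\[
\textstyle\sum_{k\le11}\sigma_k\approx13.5295\,,\qquad\sum_{k\le11}k\,\sigma_k\approx47.1409\,,\qquad\sigma_{12}\approx0.05944\,.
\]
For $k\ge12$, the ratios of consecutive terms lie in $(0.5,0.587)$ for the first series and in $(0.5,0.636)$ for the second. Therefore $13.64<S(1)<13.68$ and $47.1<S'(1)<49.2$, and
\begin{equation}\label{num}
0.657<B<0.66\,,\qquad0.18<a<0.195\,.
\end{equation}

Next we define $\Phi(z):=\D(z,z)$ and $\K(z):=\Phi(z)/z$. Since $f(t)=O(t^3)$ and $f'(t)=O(t^2)$, the function $\K$ is bounded and $\D(0_+,z)=0$. Dividing $\partial_t\D$ by $z-t$ and using~\eqref{fG}, we get
\begin{equation}\label{Q}
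\partial_t\D(t,z)=(z-t)\,\Q(t,z)\,,\qquad\Q(t,z):=(v^2+5)\,G-\Big(v+\frac1t\Big)\,N-6\,t^4\,.
\end{equation}
With
\[
\I(t,z):=\Phi(z)-\D(t,z)=\int_t^z(z-s)\,\Q(s,z)\,ds\,,
\]
Inequality (C) for $t\le1$ is equivalent to
\begin{equation}\label{Cbis}
\I(t,z_1)+\I(t,z_2)\ge(z_2-z_1)\,\big(\K(z_2)-\K(z_1)\big)\,.
\end{equation}
The function $\Q$ takes small negative values near $(t,z)=(0.8,1)$, and $\K$ increases near $0$. The next three lemmas show that neither defect is large enough to matter.

\begin{lem}\label{lem:Q}
Let $\psi(w):=18.1-211\,w+646\,w^2-382\,w^3$. For $t,z\in(0,1]$ we have $G(t)\ge a\,t$ and
\[
\Q(t,z)\ge t\,\Big(\frac{\psi(1-t)}{340}+0.16\,v\,(v-1)\Big)\,.
\]
\end{lem}

\begin{proof}
Write $G=a\,t+1.2\,t^4+E$. Then $E(0)=E'(0)=E''(0)=0$, and $E'''=B\,u_3/170$ is positive and decreasing, with $E'''(0)=24\,a$. Hence $0\le E\le4\,a\,t^3$ and $E/t^3$ is decreasing, that is, $t\,E'\le3\,E$. It follows that $G\ge a\,t$, that $N\le1.8\,t^3+E/t$, and that
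\[
2\,G-N\ge2\,a\,t-1.8\,t^3+2.4\,t^4+(2-1/t)\,E\,.
\]
By~\eqref{num}, the right-hand side is at least $t\,(0.36-1.8\,t^2+2.4\,t^3)\ge0.21\,t$ if $t\ge1/2$. It is at least $t\,(0.36-0.72\,t-0.36\,t^2+2.4\,t^3)$ if $t\le1/2$, and the minimum of this cubic, at $t=(1+\sqrt{41})/20$, is $\approx0.166$. Thus
\[
\Q(t,z)-\Q(t,1)=(v-1)\,\big((v-1)\,G+2\,G-N\big)\ge0.16\,v\,(v-1)\,t\,.
\]

It remains to estimate $\Q(t,1)$. From $2\,t^2\,\Q(t,1)=(1+t+12\,t^2)\,G-t\,(1+t)\,G'-12\,t^6$ we obtain
\begin{multline*}
340\,t^2\,\Q(t,1)=30-261\,w+1332\,w^2-2976\,w^3+3312\,w^4\\
-1836\,w^5+408\,w^6-B\sum_{k\ge0}s_k\,w^k=:\sum_{k\ge0}q_k\,w^k\,,
\end{multline*}
where, with $\sigma_{-1}=\sigma_{-2}=0$,
\[
s_k=2\,(k+1)\,\sigma_{k+1}+(14-3\,k)\,\sigma_k+(k-26)\,\sigma_{k-1}+12\,\sigma_{k-2}\,.
\]
In particular $s_0=18$, $s_1=33/5$, $s_2=-16/5$ and $s_3=-174/35$. We claim that $s_k>0$ for $k\ge7$. With $e_k:=2-\sigma_{k-1}/\sigma_k=4\,(k+5)/(k^2+5\,k+10)$, we have
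\[
\frac{s_k}{\sigma_k}=13+\frac4{k+4}-(k-2)\,e_k-12\,e_{k-1}\,(2-e_k)\,.
\]
For $k=7,8,9,10$, this is $\approx0.46$, $1.14$, $1.73$, $2.26$. For $k\ge11$ it is positive because $(k-2)\,e_k<4$ and $e_{k-1}\le3/8$. Hence $q_k<0$ for all $k\ge7$.

Since $N=O(t^2)$, we have $\Q(t,1)=O(t)$, and the series $\sum q_k\,w^k$ has a zero of order at least three at $w=1$. Therefore $\sum_kp(k)\,q_k=0$ for every polynomial $p$ of degree at most two. Dividing by $(1-w)^3$, we find that $340\,\Q(t,1)/t=\sum_{j\ge0}c_j\,w^j$ with
\[
c_j=\sum_{k\le j}\binom{j-k+2}2\,q_k=-\sum_{k\ge j+3}\binom{k-j-1}2\,q_k\,.
\]
The second expression shows that $c_j>0$ for $j\ge4$. The first one gives
\[
c_0=30-18\,B\,,\quad c_1=-171-60.6\,B\,,\quad c_2=729-124.6\,B\,,\quad c_3=-246-\tfrac{7176}{35}\,B\,.
\]
As $B<0.66$, these numbers are larger than the corresponding coefficients of $\psi$.
\end{proof}

The critical points of $\psi$ are $\approx0.198$ and $\approx0.929$. On $[0,1]$ one checks that
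\begin{equation}\label{psi}
\psi>-1.32\,,\qquad\psi>0\mbox{ outside }[0.14,0.26]\,,\qquad\psi>26\mbox{ on }[1/2,1]\,.
\end{equation}

\begin{lem}\label{lem:I}
If $z\le0.975$, then $\Q(\cdot,z)>0$ on $(0,1]$. For all $t\in[0,1]$ and $z\in(0,1]$ with $t\ne z$, we have $\I(t,z)>0$. In particular $\Phi(z)=\I(0,z)>0$.
\end{lem}

\begin{proof}
Let $\varepsilon=1-z\le v-1$. By Lemma~\ref{lem:Q}, $340\,\Q(s,z)\ge s\,\big(\psi(1-s)+54\,\varepsilon\big)$. By~\eqref{psi}, this is positive if $\varepsilon\ge0.025$ or if $s>0.86$. We are left with the case $\varepsilon<0.025$ and $t<z$, where
\[
340\,\I(t,z)\ge F(W):=\int_\varepsilon^W(w-\varepsilon)\,(1-w)\,\big(\psi(w)+54\,\varepsilon\big)\,dw\,,\qquad W=1-t\,.
\]
The last factor is positive at $w=\varepsilon$, decreasing on $[\varepsilon,0.19]$ and positive on $[0.26,1]$. It is therefore enough to prove that $F(W)>0$ for $W\in[0.19,0.26]$. The integrand is nonpositive on $[0,\varepsilon]$, so that
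\[
F(W)\ge\int_0^Ww\,(1-w)\,\psi\,dw-\varepsilon\int_0^W(1-w)\,\psi\,dw+54\,\varepsilon\int_0^W(w-\varepsilon)\,(1-w)\,dw\,.
\]
The first integral is equal to
\[
W^2\,\big(9.05-\tfrac{229.1}3\,W+214.25\,W^2-205.6\,W^3+\tfrac{191}3\,W^4\big)\,.
\]
The polynomial in parentheses is convex on $[0.19,0.26]$. At $0.26$ its derivative is $\approx-2.2$ and its value is $\approx0.355$. Hence the first integral is larger than $0.35\times0.19^2>0.0126$. On $[0.19,0.26]$, $\psi$ changes sign once, from negative to positive, so that the second integral is maximal at one of the endpoints. Its values there are $\approx0.947$ and $\approx0.900$. The third integral is at least $W^2/2-W^3/3-0.025\,W>0.011$. Altogether, $F(W)\ge0.0126-0.025\,(0.95-0.59)>0$.
\end{proof}

\begin{lem}\label{lem:K}
We have $\K'(t)\le0.013\,t\,(1-4\,t^2)$ on $(0,1/2]$, and $\K'\le0$ on $[1/2,1]$.
\end{lem}

\begin{proof}
By~\eqref{Q}, $\Phi'(t)=\partial_z\D(t,t)$ and $\Phi''(t)=\partial_z^2\D(t,t)+\Q(t,t)$, where $\partial_z^2\D(t,t)=G/t^2-6\,f/t^4$. Using~\eqref{fG}, we get $t^4\,\Phi''=(1+8\,t^2+5\,t^4)\,G-t\,G'-12\,t^6-6\,t^8$, that is,
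\[
170\,t^4\,\Phi''=9+9\,t^4-48\,t^6-B\,\big((1+8\,t^2+5\,t^4)\,u_0+t\,u_1\big)\,.
\]
We differentiate and use~\eqref{rec} with $j=0$:
\[
h:=170\,t^{-3}\,(t^4\,\Phi'')'=36-288\,t^2-B\,(4\,u_0+3\,t\,u_1-t^2\,u_2)\,.
\]
Then $h(0)=0$, $h'(0)=170\,a$ and $h''=B\,(4\,u_2-7\,t\,u_3+t^2\,u_4)-576$.

By~\eqref{rec} with $j=3$, we have $7\,t\,u_4\le23\,u_3$. The inequality $2\,(k+3)\,\sigma_{k+3}\ge(k+5)\,\sigma_{k+2}$ shows, coefficient by coefficient in $w$, that $(1+t)\,u_3\ge5\,u_2$. Hence $(1+t)^5\,u_2$ is nonincreasing and $B\,u_2\le144\,(1+t)^{-5}$, because $B\,u_2(0)=16\,B\,u_0(0)=144$. It follows that
\[
B\,(4\,u_2-7\,t\,u_3+t^2\,u_4)\le4\,B\,u_2\,\frac{1-\frac{51}{14}\,t}{1+t}\le576\,\frac{(1-3.6\,t)_+}{(1+t)^6}\le576\,(1-2\,t)^2\,,
\]
where the last step uses $(1-2\,t)^2\,(1+6\,t)-(1-3.6\,t)=t\,(5.6-20\,t+24\,t^2)\ge0$. Thus $h''\le-\,2304\,t\,(1-t)$ and $h\le170\,a\,t-384\,t^3+192\,t^4$.

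We have $(t^2\,\K')'=t\,\Phi''$, and both $t^4\,\Phi''$ and $t^2\,\K'=t\,\Phi'-\Phi$ vanish at $0$. Two integrations and~\eqref{num} give
\[
\frac{\K'(t)}t\le\frac a{15}-\frac{384}{5950}\,t^2+\frac4{170}\,t^3\le0.013-0.0645\,t^2+0.0236\,t^3\,.
\]
The right-hand side is at most $0.013\,(1-4\,t^2)$ on $[0,1/2]$, and it is decreasing on $[0,1]$.
\end{proof}

We now extend $f$ beyond $t=1$. Let $\Phi_1:=\Phi(1)=1-3\,f(1)$, which lies in $(0,1)$ by Lemmas~\ref{lem:Q} and~\ref{lem:I}, and set
\[
f(t):=\frac{t\,(t^6-\Phi_1)}{3\,(2\,t-1)}\quad\forall\,t\ge1\,.
\]

\begin{lem}\label{lem:cal}
The pair $(f,\K)$ is a calibration in dimension seven.
\end{lem}

\begin{proof}
\emph{Step 1: the range $t\le1$.} We prove~\eqref{Cbis} for $z_1\le z_2$. If $z_1=z_2$ or $z_1\ge1/2$, it follows from Lemmas~\ref{lem:I} and~\ref{lem:K}. Otherwise let $L=z_2-z_1$, $\bar z=\min\{z_2,1/2\}$ and $d=\bar z-z_1$. By Lemma~\ref{lem:Q} and~\eqref{psi}, for $s\le1/2$ we have $\Q(s,z)\ge0.07\,s$ for all $z$, and $\Q(s,z)\ge0.39\,s$ if $z\le1/2$. We also know that $\Q(\cdot,z_1)>0$ and $\I(\bar z,z_2)\ge0$. Whatever the position of $t$ with respect to $[z_1,\bar z]$, this yields
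\[
\I(t,z_1)+\I(t,z_2)\ge\int_{z_1}^{\bar z}\mu(s)\,ds\,,\qquad\mu(s):=\min\big\{(s-z_1)\,\Q(s,z_1),\,(z_2-s)\,\Q(s,z_2)\big\}\,.
\]
Since $\K(z_2)-\K(z_1)\le\int_{z_1}^{\bar z}\K'\,ds$, it is enough to prove that $\int_{z_1}^{\bar z}(\mu-L\,\K')\,ds\ge0$. Write $s=z_1+\theta\,d$ with $\theta\in[0,1]$, so that $z_2-s\ge(1-\theta)\,L$.

If $z_2\le1/2$, then $d=L$, $\mu\ge0.39\,L\,s\,\min\{\theta,1-\theta\}$ and $\K'\le0.013\,s$. The claim follows from $\int_0^1s\,\min\{\theta,1-\theta\}\,d\theta=\frac14\int_0^1s\,d\theta$.

If $z_2>1/2$, we use $L\le1$, $d\le1/2$ and $1-4\,s^2\le4\,d\,(1-\theta)$ to get
\[
\mu\ge d\,L\,s\,\min\{0.39\,\theta,\,0.14\,(1-\theta)\}\,,\qquad L\,\K'\le d\,L\,s\times0.052\,(1-\theta)\,.
\]
The graph of the minimum bounds a triangle of area larger than $0.05$, whose centroid has abscissa larger than $1/3$. The graph of $0.052\,(1-\theta)$ bounds a triangle of area $0.026$, whose centroid has abscissa $1/3$. As $s$ is a positive, increasing, affine function of $\theta$, the claim follows again.

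\emph{Step 2: the range $t\ge1$.} By definition of $f$ we have $\D(t,1)=\Phi_1$, and
\[
f'=\frac{2\,\Phi_1}{2\,t-1}+\Big(\frac6t-\frac1{t\,(2\,t-1)}\Big)\,f>0\,.
\]
At $t=1$ this gives $f'=2-f(1)$, which is also the value of $G(1)$ by~\eqref{fG}. Hence $f$ is of class $C^1$. With $b:=f'-3\,f/t-2\,f$, we can write
\[
\D(t,z)=\Phi_1+(1-z)\,\Big(b+\frac{v-1}2\,(f'-6\,f)-(v-1)^2\,f\Big)\,.
\]
Each of the three functions
\[
b=\frac{2\,\Phi_1}{2\,t-1}-\frac{4\,(t-1)^2}{t\,(2\,t-1)}\,f\,,\qquad f'-6\,f=b-\Big(4-\frac3t\Big)\,f\qquad\mbox{and}\qquad-f
\]
attains its maximum over $[1,\infty)$ at $t=1$. Therefore $\D(t,z)\le\D(1,z)$, and (C) follows from Step~1.

Finally, $f$ is positive by Lemma~\ref{lem:Q} and Step~2, $\K$ is positive by Lemma~\ref{lem:I}, and equality holds in (C) for $t=z_1=z_2$ by definition of $\K$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
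\section{Equality: a rigidity result}\label{Sec:Rigidity}

\begin{proof}[Proof of Theorem~\ref{Thm:Main}]
The inequality $|\Sigma|\le|\S^6|$ follows from Lemmas~\ref{lem:crit} and~\ref{lem:cal}. According to~\cite[Theorem~1]{Ros}, a compact manifold with $\Ric\ge0$ and $H>0$ satisfies $n\,|M|\le(n-1)\int_\Sigma H^{-1}\,dx$. Hence $7\,|M|\le|\Sigma|\le|\S^6|=7\,|\mathbb B^7|$, and equality for the volume implies equality for the area.

Assume that $|\Sigma|=|\S^6|$. Then~\eqref{chain} is a chain of equalities, and there is a point $y$ for which equality holds in Lemmas~\ref{lem:div} and~\ref{lem:bishop}. In particular $\Pi=1$. The set $U$ has full measure in $\S^6_+$. It is also closed in $\S^6_+$, because a limit of chords whose initial direction is transversal is a chord. Thus $U=\S^6_+$, and by continuity $R(\cdot,\gamma')\,\gamma'=0$ along every chord issued from $y$. The Jacobi fields along these chords are then those of the Euclidean space, so that $\exp_y$ is a local isometry on
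\[
\Omega:=\big\{s\,\xi\,:\,\xi\in\S^6_+\,,\;0<s<\ell(\xi)\big\}\subset T_yM\,,
\]
up to the hypersurface $\{\ell(\xi)\,\xi\}$. It maps $\Omega$ onto the interior of $M$, since every interior point is joined to $y$ by a minimizing geodesic. It is injective on $\Omega$, since these geodesics keep minimizing until they reach $\Sigma$.

The hypersurface $\{\ell(\xi)\,\xi\}$ is connected and all its principal curvatures are equal to $1$, so that it lies in a sphere of radius $1$. Moreover $\ell(\xi)\to0$ when $\xi$ becomes tangent to $\Sigma$, as there is no tangential chord. Hence $\Omega$ is an open ball of radius $1$, and $M$ is isometric to its completion. The converse is obvious.
\end{proof}

Let us conclude with a comment on the dimension. For general $m$, Equation~\eqref{ODEf} becomes
\[
(1-t^2)\,f''-\Big(\frac2t+(m-2)\,t\Big)\,f'-m\,f+2\,m\,t^m=0\,,
\]
and $\K(1)=1-m\,f(1)/2$. For $n=7$ we have $\K(1)=(5-3\,B)/170\approx0.018$. For $n=8$, the solution which vanishes at $0$ and is smooth at $1$ is $f(t)=(5\,t^3+14\,t^5+26\,t^7)/156$, and it gives $\K(1)=-1/104$. The construction therefore stops at $n=7$, and some further information on $M$ would be needed in dimension eight.

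%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
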